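# The boundary Harnack principle for the parabolic $p$-Laplace equation in rough cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which NTA cylinders support the intrinsic boundary Harnack principle for $u_t=\Delta_pu$. For $1<p<2$, all of them do. For $p>2$, the principle holds if and only if positive $p$-harmonic functions vanish at the boundary to order less than $p/(p-2)$, uniformly in scale. When it holds, quotients of solutions are Hölder continuous up to the boundary in Lipschitz cylinders, and continuous up to the boundary in NTA cylinders if $p>n$. The last result rests on a new elliptic Liouville theorem, which also solves the $p$-Martin boundary problem in NTA domains for $p>n$.

## 1. Introduction

Throughout, $n\ge2$, $1<p<\infty$ and $p\neq2$. We study nonnegative continuous weak solutions of
$$u_t=\Delta_pu=\operatorname{div}A(\nabla u),\qquad A(z)=|z|^{p-2}z,$$
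that vanish on part of the lateral boundary of a cylinder with base $\Omega\subset\mathbb R^n$.

### Previous results

For the heat equation, the boundary Harnack principle in Lipschitz cylinders is classical [FGS]. For $p\ne2$ it has been known when $\Omega$ is $C^{1,1}$. This is due to Kuusi, Mingione and Nyström [KMN] for $2n/(n+1)<p<2$, and to Avelin, Kuusi and Nyström [AKN] for $p>2$, where an intrinsic waiting time is needed. In that setting, barriers show that solutions decay linearly. Carleson estimates are available in Lipschitz and NTA cylinders [AGS, AKN]. Avelin [Av] gave an example in a conical domain, with $p>2$, of a solution whose support never reaches the boundary.

For $p$-harmonic functions, Lewis and Nyström [LN1, LN2] proved the boundary Harnack inequality, Hölder continuity of quotients, and uniqueness of Martin functions in Lipschitz domains. See [LN3] for domains well approximated by Lipschitz ones. Their method rests on the bound $|\nabla V|\gtrsim V/\operatorname{dist}(\cdot,\partial\Omega)$, which is unavailable in general NTA domains. Hara [H] recently proved the elliptic boundary Harnack inequality, that is, boundedness of quotients, in uniform domains. To my knowledge, the continuity of quotients and the identification of the Martin boundary in NTA domains, due to Jerison and Kenig [JK] for $p=2$, were not known for any $p\ne2$ when $n\ge3$.

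### Results

Write $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$. A domain is *$(M,r_0)$-NTA*, where $r_0\le\infty$, if the following hold.

- For $\xi\in\partial\Omega$ and $r<r_0$, both $B(\xi,r)\cap\Omega$ and $B(\xi,r)\setminus\Omega$ contain an open ball of radius $r/M$. The centre of the first is denoted $a_r(\xi)$.
- Any $x,y\in\Omega$ with $|x-y|<r_0$ are joined in $\Omega$ by a curve of length at most $M|x-y|$, each point $z$ of which is within arclength $Md(z)$ of an endpoint.

Let $\Omega$ be a bounded NTA domain, and let $V$ be the $p$-capacitary potential in $\Omega$ of a fixed closed ball $B_0\subset\Omega$. Let $L=L(n,p,M)$ be the large constant from Section 2, and fix $r_1$ with $L^2r_1<\min\{r_0,\operatorname{dist}(B_0,\partial\Omega)\}$.

The *decay index* $\gamma_p(\Omega)$ is the infimum of those $\gamma$ for which there is a $K$ such that
$$V(x)\ge K^{-1}\Big(\frac{d(x)}r\Big)^\gamma V(a_r(\xi))\qquad(\xi\in\partial\Omega,\ r\le r_1,\ x\in\Omega\cap B(\xi,r)).\tag{1.1}$$
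It is finite by Harnack's inequality.

Given $\xi\in\partial\Omega$, $r\le r_1$ and $\mu>0$, put $\tau=\mu^{2-p}r^p$. We call $u$ *$(\Lambda,T)$-admissible* if it is a solution in $(\Omega\cap B(\xi,Lr))\times(-\tau,3T\tau]$, vanishes continuously on the part of the lateral boundary over $\partial\Omega$, and satisfies
$$0\le u\le\Lambda\mu,\qquad u(a_r(\xi),0)\ge\mu .$$
Its normalized quotient is
$$f(x,t)=\frac{u(x,t)}{\mu}\,\frac{V(a_r(\xi))}{V(x)}.$$
All constants below are independent of $u,\xi,r,\mu$.

**Theorem 1.** *For a bounded NTA domain $\Omega$, the following are equivalent.*

*(a) $(p-2)\gamma_p(\Omega)<p$.*

*(b) For every $\Lambda\ge1$ there are $T,c,C>0$ such that every $(\Lambda,T)$-admissible $u$ satisfies*
$$c\le f\le C\quad\text{in }(\Omega\cap B(\xi,2r))\times[T\tau,3T\tau].$$

*(c) For every $\Lambda\ge1$ there is $T>0$ such that every $(\Lambda,T)$-admissible $u$ is positive in $\Omega\cap B(\xi,r)$ at time $3T\tau$.*

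*If $p>2$ and (a) holds, then $T$, $c$ and $C/\Lambda$ can be taken independent of $\Lambda$.*

Part (b) gives the boundary Harnack inequality $c/C\le u_1/u_2\le C/c$ for any two admissible solutions. If (a) fails, so does this inequality, because $\mu V/V(a_r(\xi))$ is positive and is admissible for large $\Lambda$. For $p>2$, the Carleson estimate of [AKN] supplies upper bounds for $u$ in terms of one later interior value.

**Theorem 2.** *Let $\Omega$ be a bounded Lipschitz domain satisfying (a), and let $u$ be as in (b). There are $C,\kappa>0$, depending only on $\Omega,p,\Lambda$, such that on $(\Omega\cap B(\xi,r))\times[2T\tau,3T\tau]$,*
$$|f(x,t)-f(y,t')|\le C\Big(\frac{|x-y|}r+\frac{|t-t'|}\tau\Big)^\kappa.\tag{1.2}$$

**Theorem 3.** *Let $p>n$, and let $\Omega$ be any bounded NTA domain.*

*(i) Let $W_1,W_2$ be positive and $p$-harmonic in $\Omega\cap B(\xi,Lr)$, where $Lr<r_0$, and let both vanish continuously on $\partial\Omega\cap B(\xi,Lr)$. Then, for $0<s\le1$,*
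$$\operatorname*{osc}_{\Omega\cap B(\xi,sr)}\log(W_1/W_2)\le\omega(s),$$
*where $\omega$ depends only on $n,p,M$ and $\omega(0+)=0$.*

*(ii) For each $\xi\in\partial\Omega$, any two positive $p$-harmonic functions in $\Omega$ that vanish continuously on $\partial\Omega\setminus\{\xi\}$ are proportional.*

*(iii) If (a) holds, then (1.2) holds with the power replaced by a modulus of continuity depending only on $\Omega,p,\Lambda$.*

We obtain no rate in Theorem 3. For $p\le n$, continuity of quotients in general NTA domains is left open.

**Examples.** Condition (a) is automatic for $p<2$. For $p>2$, let $\lambda(k)>0$ be the degree of the positive homogeneous $p$-harmonic function that vanishes on the boundary of the cone $\{x_n>k|x'|\}$ [Kr]. By comparison, $\gamma_p\le\lambda(k)$ if $\Omega$ has Lipschitz constant less than $k$, and $\gamma_p\ge\lambda(k)$ if $\Omega$ has such a conical tip. So the critical Lipschitz constant is determined by $\lambda(k)=p/(p-2)$, and all $C^1$ domains satisfy (a).

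For a square, $\gamma_p$ is the root $\lambda>1$ of $4(\lambda-1)^2=\lambda^2-\lambda\frac{p-2}{p-1}$ [Kr, Ar]. Hence the principle holds over a square exactly when $p<(10+2\sqrt{13})/3\approx5.74$.

### Method

We replace barriers by a De Giorgi iteration whose levels are the stationary solutions $kV$. Under condition (a), Hardy's inequality makes every error term of lower order.

For Theorem 3, the difficulty is that the critical set might disconnect the domain, and no strong comparison principle is known across it. We show that after blow-up its complement has a bounded number of components. If a quotient were nonconstant, repeated rescaling would produce arbitrarily many components.

## 2. Standard tools

**(A) Elliptic estimates** [HKM, AS, LN3]. There are $L\ge40$, $C$ and $0<\alpha\le\beta$, depending only on $n,p,M$, with the following properties when $Lr<r_0$. Points of $\Omega\cap B(\xi,5r)$ are joined to $a_r(\xi)$ by Harnack chains in $B(\xi,Lr/4)$. If $W>0$ is $p$-harmonic in $\Omega\cap B(\xi,Lr)$, vanishes continuously on $\partial\Omega\cap B(\xi,Lr)$, and has $W(a_r(\xi))=1$, then on $\Omega\cap B(\xi,5r)$,
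$$C^{-1}(d/r)^\beta\le W\le C(d/r)^\alpha,\qquad|\nabla W|\le CW/d.\tag{2.1}$$

**(B) Hardy's inequality** [Le]. If $B$ is a ball of radius less than $r_0$ and $q>1$, then
$$\int|\varphi/d|^q\le C\int|\nabla\varphi|^q\qquad(\varphi\in W^{1,q}_0(\Omega\cap B)).$$
With Caccioppoli's inequality, this gives $\int_{\Omega\cap B(\xi,4r)}(W/d)^p\le Cr^{n-p}$ in the setting of (A).

**(C) Parabolic theory** [DB, IJS, KL]. Bounded solutions and their gradients satisfy interior Hölder estimates on backward cylinders. The comparison principle holds in bounded cylinders. The continuous Dirichlet problem is solvable when the base has exterior corkscrews.

For $p>2$ we have $u_t\in L^{p/(p-1)}_{\rm loc}$ [Li], and the intrinsic Harnack inequality holds:
$$u(x_0,t_0)\le C_h\inf_{B(x_0,s)}u(\cdot,t_0+\vartheta s^p),\qquad\vartheta=(c_h/u(x_0,t_0))^{p-2},$$
provided $u\geq0$ is a solution in $B(x_0,4s)\times\{|t-t_0|<\vartheta(4s)^p\}$.

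For functions with zero lateral values and $q>1$, we use the Sobolev inequality
$$\iint|\varphi|^{q(1+2/n)}\le C\Big(\sup_t\int\varphi^2\Big)^{q/n}\iint|\nabla\varphi|^q.\tag{2.2}$$

**(D) Linearization.** We have $A(z)-A(z')=\mathcal A(z-z')$ for a symmetric matrix $\mathcal A$ with eigenvalues comparable to $(|z|+|z'|)^{p-2}$. Where this quantity is bounded above and below, Moser's Harnack inequality [Mo] applies to nonnegative differences of solutions. In particular, the strong maximum principle holds there.

**(E) Compactness.** Let $\Omega_j$ be $(M,r_j)$-NTA, with $0\in\partial\Omega_j$ and $r_j\to\infty$. Along a subsequence, the functions $d_j$ converge locally uniformly to the distance function of an $(M,\infty)$-NTA domain, because corkscrew balls and connecting curves pass to the limit. Solutions that are locally bounded by $Cd_j^\alpha$, extended by zero, subconverge locally uniformly. Their gradients converge locally uniformly inside the limit domain.

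We test parabolic equations using Steklov averages. When $w\ge0$ vanishes continuously on the lateral boundary, testing with $w$ means testing with $(w-\delta)_+$ and letting $\delta\to0$.

## 3. From small differences to small relative differences

Write $D_s=\Omega\cap B_s$ and $Q_s=D_s\times(-s,0]$. In this section $r_0>1$, and the origin need not lie on $\partial\Omega$.

**Lemma 3.1.** *Let $W$ be $p$-harmonic in $D_1$ and vanish continuously on $\partial\Omega\cap B_1$. Suppose that in $D_1$*
$$d\le K,\qquad K^{-1}d^\gamma\le W\le K,\qquad|\nabla W|\le KW/d,\qquad\int_{D_1}|\nabla W|^p\le K.$$
*Assume either that $\gamma(p-2)<p$, or that the function $u$ below is independent of $t$. For every $\delta\in(0,\frac12]$ there is $\varepsilon=\varepsilon(n,p,M,K,\gamma,\delta)>0$ such that the following hold.*

*$(+)$ If $u\le K$ is a continuous subsolution in $Q_1$, vanishing continuously on $\partial\Omega$, and $\|(u-W)_+\|_{L^p(Q_1)}\le\varepsilon$, then $u\le(1+\delta)W$ in $Q_{1/2}$.*

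*$(-)$ If $u\ge0$ is a continuous supersolution in $Q_1$ and $\|(W-u)_+\|_{L^p(Q_1)}\le\varepsilon$, then $u\ge(1-\delta)W$ in $Q_{1/2}$.*

*Proof.* Assume first that $\gamma(p-2)<p$, and set
$$\theta=\min\{1,\ p-\gamma(p-2)\}>0.\tag{3.1}$$
Let $k_j=1\pm\delta(1-2^{-j})$ and $w_j=(\pm(u-k_jW))_+$, so that $w_j\le K$. Let $s_j=\frac12+2^{-j-1}$. Take standard cutoffs $\eta_j$, equal to $1$ on $Q_{s_{j+1}}$ and supported in $B_{s_j}\times(-s_j,0]$. With $\ell=\max\{p,2\}$ and $\varphi_j=w_j\eta_j^\ell$, define
$$E_j=\sup_t\int\varphi_j^2+\iint|\nabla\varphi_j|^p,\qquad Y_j=\iint_{Q_{s_j}\cap\{w_j>0\}}|\nabla W|^p,$$
$$X_j=\iint_{Q_{s_j}}\big(w_j^p+w_j^2+\mathbf 1_{p>2}|\nabla W|^{p-2}w_j^2\big).$$

*Energy estimate.* Put $\Phi(s)=(|\nabla W|+s)^{p-2}s^2$. This function satisfies $\Phi(s)s'/s\le\epsilon\Phi(s)+C_\epsilon\Phi(s')$, and $\Phi(s/\eta)\le\eta^{-\ell}\Phi(s)$ for $0<\eta\le1$. Subtract the equations of $u$ and $k_jW$ and test with $\varphi_j$. By (D),
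$$\sup_t\int w_j^2\eta_j^\ell+\iint\Phi(|\nabla w_j|)\eta_j^\ell\le C^{j+1}X_j.$$
Considering $s\ge|\nabla W|$ and $s<|\nabla W|$ separately gives
$$s^p\lesssim\Phi(s)+\mathbf 1_{p<2}\,\Phi(s)^{p/2}|\nabla W|^{p(1-p/2)}.\tag{3.2}$$
Hence
$$E_j\le C^{j+1}\big(X_j+\mathbf 1_{p<2}X_j^{p/2}Y_j^{1-p/2}\big).\tag{3.3}$$
Since $Y_0\le K$ and $X_0\lesssim\varepsilon^{\min\{p,2\}}$, the quantity $E_0$ is small when $\varepsilon$ is small.

*Iteration.* On $G_j=Q_{s_{j+1}}\cap\{w_{j+1}>0\}$ we have $\varphi_j=w_j\ge\delta2^{-j-1}W$. Therefore
$$|\nabla W|\le C2^j\varphi_j/d,\qquad d^\gamma\le C2^j\varphi_j\qquad\text{on }G_j.$$
If $p>2$, the second inequality gives $w_j^2\le C^{j+1}(\varphi_j/d)^pd^{\,p-\gamma(p-2)}$ on $G_j$. If $p<2$, then $w_j^2\le Cw_j^p$. In both cases,
$$Y_{j+1}\le C^{j+1}\iint_{G_j}(\varphi_j/d)^p,\qquad X_{j+1}\le C^{j+1}\iint_{G_j}(\varphi_j/d)^pd^\theta.$$
Let $N=p+2p\gamma/n$. Hardy's inequality and (2.2) give
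$$\iint_{G_j}(\varphi_j/d)^p\le CE_j,$$
$$\iint_{G_j}(\varphi_j/d)^pd^N\le C^{j+1}\iint\varphi_j^{p(1+2/n)}\le C^{j+1}E_j^{1+p/n}.$$
By Hölder's inequality, $X_{j+1}\le C^{j+1}E_j^{1+\theta p/(nN)}$. Also $Y_{j+1}\le C^{j+1}E_j$.

Now (3.3) gives $E_{j+1}\le C^{j+1}E_j^{1+\kappa}$ for some $\kappa>0$, as long as $E_j\le1$. So $E_j\to0$ if $\varepsilon$ is small, which proves the assertion.

*The stationary case.* Only $p>2$ remains. Omit the time variable, the term $\sup_t\int\varphi_j^2$ in $E_j$, and the term $w_j^2$ in $X_j$. Take $\theta=1$, and replace (2.2) by the Sobolev inequality $\int\varphi_j^{p(1+2/n)}\le CE_j^{1+2/n}$. The same iteration then works for any $\gamma$. ∎

Let $W_1,W_2$ be as in (A). Applying the stationary case to $u=cW_1$ and $W=W_2$, with $c$ small, and then exchanging their roles, we obtain
$$C^{-1}\le W_1/W_2\le C\quad\text{in }\Omega\cap B(\xi,2r).\tag{3.4}$$
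This is the NTA case of Hara's inequality [H].

## 4. Proof of Theorem 1

Clearly (b) implies (c).

### (a) implies (b)

Fix $\gamma$ in (1.1) with $\gamma(p-2)<p$. After scaling and multiplying $V$ by a constant, we may assume $\xi=0$, $r=\mu=1$ and $V(a)=1$, where $a=a_1(0)$.

**Upper bound.** Let $k=C_1\Lambda$ and $s=\min\{1,k^{(p-2)/p}\}$, so that $k^{2-p}s^p\le1$. For $\zeta\in\partial\Omega\cap B_3$ and $t_*\in[0,3T]$, the function
$$k^{-1}u(\zeta+sx,\ t_*+k^{2-p}s^pt)$$
is a solution in the corresponding $Q_1$, and is at most $1/C_1$. For large $C_1$, Lemma 3.1 applies with $W=V(\zeta+sx)/V(a_s(\zeta))$. It gives $u\le Cks^{-\beta}V$ at points of $D_2$ with $d<s/2$. At the other points of $D_2$, the same bound follows from (2.1). Note that $s=1$ when $p>2$.

**Lower bound.** We first show that a persistent source fills the domain in bounded time.

**Lemma 4.1.** *Suppose $B(a,4b)\subset D_1$. There are $S,c>0$, depending only on $\Omega,p,b$, with the following property. If $S'\ge S$, and $\hat u\ge0$ is a continuous supersolution in $D_L\times(0,S']$ with $\hat u\ge1$ on $B(a,2b)\times(0,S']$, then $\hat u\ge cV$ in $D_2\times[S,S']$.*

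*Proof.* Let $W$ be the capacitary potential of $\overline B(a,b)$ in $D_{L/2}$. Then $\int|\nabla W|^p\le C$. Harnack chains, together with (3.4) in small boundary balls, give $W\approx V$ in $D_3$.

The function $z=(W-\hat u)_+$ vanishes on $B(a,2b)$ and on $\partial D_{L/2}$. Testing with $z$ shows that $\int z^2\,dx$ is nonincreasing in time and that $\iint\Phi(|\nabla z|)\le C$. So $\int\Phi(|\nabla z|)\,dx\le C/S$ at some time before $S/2$. By (3.2) and Poincaré's inequality, $z$ is small in $L^p$ at that time. Since $0\le z\le1$ and $\int z^2$ is nonincreasing, $\sup_{t\ge S/2}\|z(\cdot,t)\|_p$ tends to zero as $S\to\infty$, uniformly in $\hat u$.

For large $S$, apply Lemma 3.1$(-)$, rescaled, in the balls $B(y,b/2)$ with $y\in D_2\setminus B(a,2b)$. It gives $\hat u(y,t)\ge W(y)/2$ for $t\ge S$. ∎

*The case $p<2$.* The interior Hölder estimate gives $b,T>0$, depending on $\Lambda$, such that $u\ge\frac12$ on $B(a,2b)\times[0,3T]$. Choose $\lambda\le\frac12$ with $\lambda^{2-p}S\le T$, and apply the lemma to $\lambda^{-1}u(x,\lambda^{2-p}t)$.

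*The case $p>2$.* We shall take $T\ge1$. The intrinsic Harnack inequality gives $b,c_1>0$, depending only on $n,p,M$, and a time $t_1\in(0,1]$ such that $u(\cdot,t_1)\ge c_1$ on $B(a,4b)\subset D_1$.

Let $q=p/(p-2)$ and $\psi=(1-|x-a|^2/(4b)^2)_+^q$. Since $(q-1)(p-1)=q+1$, direct differentiation gives $\Delta_p\psi\ge-C\psi$. So for a large fixed $k$, the function
$$c_1(1+k(t-t_1))^{-1/(p-2)}\psi$$
is a subsolution. By comparison, it lies below $u$ for $t\ge t_1$.

We use the change of variables from [Ku, AKN]:
$$\tilde u(x,s)=e^{ks/(p-2)}\,u\big(x,\ t_1+(e^{ks}-1)/k\big).$$
Then $\tilde u_s-\Delta_p\tilde u=\frac k{p-2}\tilde u\ge0$. Moreover, $\tilde u\ge\lambda:=c_1(3/4)^q$ on $B(a,2b)$ for all $s\ge0$ for which it is defined. Apply Lemma 4.1 to $\lambda^{-1}\tilde u(x,\lambda^{2-p}s)$. For some $T$ and $c$ independent of $\Lambda$, this gives
$$u(x,t)\ge c(1+t)^{-1/(p-2)}V(x)\qquad(x\in D_2,\ T\le t\le3T).$$
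This proves (b).

### (c) implies (a)

We may assume $p>2$. Put
$$v(\xi,s)=\sup_{\Omega\cap B(\xi,s)}V\approx V(a_s(\xi)),\qquad\tau(\xi,s)=s^pv(\xi,s)^{2-p}.\tag{4.1}$$
By (2.1), these quantities change by bounded factors when $s$ does.

Fix $\xi$ and $r$, and let $\mu=V(a_r(\xi))/2$. Solve the equation in $(\Omega\cap B(\xi,Lr))\times(-\tau,\infty)$ with data $(V-\mu)_+$ on the parabolic boundary. By comparison, $(V-\mu)_+\le u\le V$. So $u$ is $(\Lambda,T)$-admissible for a fixed $\Lambda$ and every $T$. By (2.1), it vanishes initially in $B(\xi,s_0)$, where $s_0=cr$.

Suppose that $u(\cdot,t')=0$ in $\Omega\cap B(\xi,s)$. For $y\in\Omega\cap B(\xi,s/2)$, compare $u$ in $\Omega\cap B(y,s/2)$ with the exact solution
$$c_{n,p}\Big(\frac{|x-y|^p}{t'+2h-t}\Big)^{1/(p-2)},\qquad t'\le t\le t'+h.$$
If $h=c\,\tau(\xi,s)$ with $c$ small, this solution exceeds $v(\xi,s)$ on $|x-y|=s/2$. It vanishes at $y$. Hence $u=0$ in $\Omega\cap B(\xi,s/2)$ throughout $[t',t'+h]$.

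Iterating this and using (c), we obtain
$$c\sum_{j\ge0}\tau(\xi,2^{-j}s_0)\le(1+3T)\tau.$$
Thus $H(r)=\int_0^r\tau(\xi,s)\,ds/s$ satisfies $H(r)\le C\tau(\xi,r)=CrH'(r)$ for all $r\le r_1$. Integrating gives $H(s)\le(s/r)^{1/C}H(r)$. Since $H(s)\approx\tau(\xi,s)$, it follows that
$$v(\xi,s)\gtrsim(s/r)^\gamma v(\xi,r),\qquad\gamma=\frac{p-1/C}{p-2}.$$
Apply this at a boundary point nearest to $x$, with $s=d(x)$, and use (2.1). This gives (1.1), and hence (a). ∎

## 5. Proof of Theorem 2

Keep the normalization $\xi=0$, $r=\mu=V(a)=1$, so that $f=u/V$. Use the notation (3.1) and (4.1). By (1.1) and (2.1),
$$\tau(\zeta,s')\lesssim(s'/s)^\theta\tau(\zeta,s)\quad(s'\le s),\qquad s^{C}\lesssim\tau(\zeta,s)\lesssim s^\theta.\tag{5.1}$$
For $\zeta\in\partial\Omega\cap B_{3/2}$, $t_*\in[2T,3T]$ and small $s$, let
$$\mathcal Q(\zeta,t_*,s)=(\Omega\cap B(\zeta,s))\times(t_*-\tau(\zeta,s),t_*].$$

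It suffices to prove $\operatorname{osc}_{\mathcal Q(\zeta,t_*,s)}f\le Cs^\kappa$. Indeed, take two points at small space-time distance $\delta$, and fix a small $\kappa_1>0$. If one of them has $d\le\delta^{\kappa_1}$, then by (5.1) both lie in such a cylinder with $s=3\delta^{\kappa_1}$. Otherwise, interior estimates bound the difference of the values of $f$ by $C\delta^{\kappa_2-C\kappa_1}$, where $\kappa_2>0$ is the interior Hölder exponent.

Put $\sigma=V/d$. In Lipschitz domains, $|\nabla V|\approx\sigma$ near $\partial\Omega$ [LN2]. This is our only use of the Lipschitz assumption. Theorem 1 and the interior gradient estimate on $B(x,d/2)\times(t-d^pV(x)^{2-p},t]$ give $|\nabla u|\lesssim\sigma$. So, by (D), for $k\approx1$ the difference $u-kV$ solves a linear parabolic equation whose coefficient matrix has eigenvalues comparable to $\sigma^{p-2}$.

Rescale $\mathcal Q(\zeta,t_*,s)$ to $Q_1$, dividing $u$ and $V$ by $v(\zeta,s)$. Let $f^+$ and $\omega>0$ be the supremum and the oscillation of $f$ on $Q^*=D_L\times(-3,0]$. We show that
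$$\operatorname{osc}_{Q_{1/2}}f\le(1-c)\omega.\tag{5.2}$$
As in [DS], we first gain in the interior and then carry the gain to the boundary.

Assume $f(a_1(0),-2)\le f^+-\omega/2$, the other case being symmetric. Let $b>0$ be small. Moser's inequality along Harnack chains, applied to $f^+V-u$, gives
$$f\le f^+-\omega'\quad\text{on }Q_1\cap\{d\ge b\},\qquad\omega'=c(b)\omega\le\omega/2.$$
Let $k_j=f^+-\omega'(1+2^{-j})/2$ and $z_j=(u-k_jV)_+/\omega'$, so that $z_j\le V$. With $s_j,\eta_j$ as in Section 3, put $\varphi_j=z_j\eta_j$ and $G_j=Q_{s_j}\cap\{z_j>0\}$.

Since $(\sigma^{p-2}+1)V^2\lesssim\sigma^pd^\theta$, the linear energy estimate gives
$$E_j:=\sup_t\int\varphi_j^2+\iint\sigma^{p-2}|\nabla\varphi_j|^2\le C^{j+1}\iint_{G_j}\sigma^pd^\theta.\tag{5.3}$$
In particular, $E_0\le Cb^\theta$ by (B).

Testing the equation of $V$ with $\varphi^2/V$ gives $\int|\nabla V|^p\varphi^2/V^2\le4\int|\nabla V|^{p-2}|\nabla\varphi|^2$. Hence $\iint\sigma^{p-2}\varphi_j^2/d^2\lesssim E_j$. On $G_{j+1}$ we have $\varphi_j\ge2^{-j-2}V$, so
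$$\iint_{G_{j+1}}\sigma^p\le C^{j+1}E_j.$$

Choose $q\ge1$ with $d^{2q}\lesssim\sigma^{p-2}$. Then $\iint|\nabla(d^q\varphi_j)|^2\lesssim E_j$. Apply (2.2), with exponent $2$, to $d^q\varphi_j$, which is at least $c2^{-j}d^{q+\beta}$ on $G_{j+1}$. For a large fixed $N$, this gives
$$\iint_{G_{j+1}}\sigma^pd^N\le C^{j+1}E_j^{1+2/n}.$$

Hölder's inequality and (5.3) now yield $E_{j+1}\le C^{j+1}E_j^{1+2\theta/(nN)}$, with $C$ independent of $b$ and $\omega$. Fix $b$ so small that $E_j\to0$. Then $f\le f^+-\omega'/2$ in $Q_{1/2}$, which proves (5.2).

By (5.1), the cylinder $Q^*$ at a fixed smaller scale lies in $Q_{1/2}$. Iterating (5.2) completes the proof. ∎

## 6. An elliptic Liouville theorem

From now on $p>n$, so in particular $p>2$. In this section $\Omega$ is $(M,\infty)$-NTA and $0\in\partial\Omega$.

### A weighted Hardy inequality

The next lemma replaces the missing lower bound for the gradient. Its pointwise ingredient is a refined Kato inequality, as in [Sa].

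**Lemma 6.1.** *Let $W$ be $p$-harmonic in $\Omega$. Let $U\subset\Omega$ be open, with $\nabla W=0$ on $\Omega\cap\partial U$. For every Lipschitz $\varphi$ with compact support in $\Omega$,*
$$\int_U|\nabla W|^{p-2}\frac{\varphi^2}{d^2}\le C(n,p,M)\int_U|\nabla W|^{p-2}|\nabla\varphi|^2,\qquad\int_UA(\nabla W)\cdot\nabla\varphi=0.$$

*Proof.* Where $g=|\nabla W|>0$, the function $W$ is smooth. There, put $\nu=\nabla W/g$ and $\mathcal B=I+(p-2)\nu\otimes\nu$. Differentiating the equation gives $\operatorname{div}(g^{p-2}\mathcal B\nabla W_{x_i})=0$. Multiplying by $W_{x_i}$ and summing,
$$\operatorname{div}(g^{p-1}\mathcal B\nabla g)=g^{p-2}\big(|D^2W|^2+(p-2)|\nabla g|^2\big).$$

Write $\nabla g=g_\nu\nu+\nabla'g$ with $\nabla'g\perp\nu$, and let $H$ be the restriction of $D^2W$ to $\nu^\perp$. Then $|D^2W|^2=g_\nu^2+2|\nabla'g|^2+|H|^2$. The equation says $\operatorname{tr}H=-(p-1)g_\nu$, so $|H|^2\ge(p-1)^2g_\nu^2/(n-1)$. Since $p>n$,
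$$\operatorname{div}(g^{p-3}\mathcal B\nabla g)=g^{p-4}\big(|H|^2-(p-1)g_\nu^2+(p-2)|\nabla'g|^2\big)\ge c\,g^{p-4}|\nabla g|^2.$$

Let $\chi_\delta=\min\{1,(g/\delta-1)_+\}\mathbf 1_U$. Test this inequality with $\varphi^2\chi_\delta$, which has compact support in $U\cap\{g>0\}$. The term containing $\nabla\chi_\delta$ has a favourable sign. Letting $\delta\to0$, we obtain
$$\int_{U\cap\{g>0\}}g^{p-4}|\nabla g|^2\varphi^2\le C\int_Ug^{p-2}|\nabla\varphi|^2.\tag{6.1}$$
The first assertion follows from (6.1) by applying (B) to $(g^{(p-2)/2}-\delta)_+\varphi\mathbf 1_U$ and letting $\delta\to0$.

For the second, test the equation of $W$ with $\varphi\chi_\delta$. The term containing $\nabla\chi_\delta$ is at most $C\int_{U\cap\{\delta<g<2\delta\}}g^{p-2}|\nabla g||\varphi|$. By (6.1) and Cauchy–Schwarz, it tends to zero. ∎

### Kernels

We treat two cases together. For the *pole* $\infty$, let $\rho(x)=|x|$. For the pole $0$, let $\rho(x)=1/|x|$.

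A *kernel* is a positive $p$-harmonic function $V$ in $\Omega$ for which $v(R)=\sup_{\{\rho=R\}}V$ satisfies
$$K^{-1}\Big(\frac d{|x|}\Big)^\beta\le\frac{V(x)}{v(\rho(x))}\le K\Big(\frac d{|x|}\Big)^\alpha,\qquad K^{-1}s^\alpha\le\frac{v(sR)}{v(R)}\le Ks^\beta\quad(s\ge1).\tag{6.2}$$
By (2.1), every positive $p$-harmonic function that vanishes continuously on $\partial\Omega$ is a kernel with pole $\infty$.

Let $m(R)=r^{n-p}v(R)^p$, where $r$ is the radius of the sphere $\{\rho=R\}$. Then
$$\int_{\Omega\cap\{\rho<R\}}(V/d)^p\le Cm(R).\tag{6.3}$$
For the pole $\infty$ this is (B). For the pole $0$, apply (B) in balls covering each dyadic annulus and sum, using $p>n$.

Fix a kernel $V$ and a function $u$ with $V\le u\le\Lambda V$. Put
$$h=u/V,\qquad P=d|\nabla V|/V,\qquad G=\{|\nabla u|+|\nabla V|>0\}.$$
Constants may now depend on $n,p,M,K,\alpha,\beta,\Lambda$.

**Lemma 6.2.** *There are $\varepsilon,C_*>0$ such that the sets*
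$$\mathcal K_R=\{R/C_*\le\rho\le C_*R,\quad d\ge|x|/C_*,\quad P\ge\varepsilon\}$$
*have the following property. Suppose that either*

*(I) $u$ is $p$-harmonic and $U$ is a component of $G$, or*

*(II) $u\in C^1(\Omega)$ is $p$-subharmonic and $U=\Omega$.*

*Then there are $R_j\to\infty$ and $x_j\in U\cap\mathcal K_{R_j}$ with $h(x_j)\to\sup_Uh$. In case (I), $U$ also meets $\mathcal K_R$ for every sufficiently large $R$.*

*Proof.* Fix $\lambda\in[\frac12,\sup_Uh)$ and put $w=(u-\lambda V)_+$. Define
$$e=\begin{cases}(|\nabla u|+|\nabla V|)^{p-2}w^2/d^2&\text{in case (I)},\\|\nabla V|^{p-2}w^2/d^2+w^p/d^p&\text{in case (II)}.\end{cases}$$
In both cases $e\lesssim(V/d)^p$.

*Step 1: an integral inequality.* Let $\eta\ge0$ be Lipschitz with compact support in $\Omega$. Test the difference of the equations of $u$ and $\lambda V$ with $w\eta^p$, integrating over $U$ only. In case (I) this is allowed by the second assertion of Lemma 6.1. By (D) and Young's inequality,
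$$\int_U(|\nabla u|+|\nabla V|)^{p-2}|\nabla w|^2\eta^p\lesssim\int_Ue\,\big(\eta^{p-2}(d|\nabla\eta|)^2+(d|\nabla\eta|)^p\big).$$
Apply the first assertion of Lemma 6.1 to $\varphi=w\eta^{p/2}$, with $W=V$ and, in case (I), also with $W=u$. In case (II), apply in addition (B) to $w\eta$. This bounds $\int_Ue\eta^p$ by the same right side. Young's inequality then gives
$$\int_Ue\,\eta^p\le C\int_Ue\,(d|\nabla\eta|)^p.\tag{6.4}$$

This extends to bounded, locally Lipschitz $\eta\ge0$ that vanish for large $\rho$ and have $d|\nabla\eta|$ bounded. To see this, multiply $\eta$ by compactly supported cutoffs $\chi_i\to1$ for which $d|\nabla\chi_i|$ is uniformly bounded and tends to zero pointwise, and use (6.3).

*Step 2: a growth alternative.* Fix $s\ge2$ with $v(sR)\ge2v(R)$ for all $R$. For a large $N$, let
$$E_R=\{V<v(R),\ \rho<NR\},\qquad J(R)=\frac1{m(R)}\int_{U\cap E_R}e.$$
By (6.3), $J\le C(N)$. Since the sets $E_R$ exhaust $\Omega$, we have $J(R)>0$ for large $R$.

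Call $R$ *good* if some $x\in U$ satisfies
$$w(x)>0,\qquad P(x)\ge\varepsilon,\qquad v(R)<V(x)<2v(R),\qquad\rho(x)<2NR.$$
By (6.2), such a point lies in $\mathcal K_R$ if $C_*$ is large in terms of $N$.

Suppose $R$ is not good. Use (6.4) with
$$\eta=\min\big\{1,\ (2-V/v(R))_+,\ (2-\rho/(NR))_+\big\}.$$
This function equals $1$ on $E_R$ and vanishes outside $E_{sR}$. Consider the set $U\cap\{w>0,\ 0<\eta<1\}$.

- Where the second entry is the minimum, $d|\nabla\eta|\le2P\le2\varepsilon$ almost everywhere.
- Where the third entry is the minimum, $\rho>NR$ and $V<2v(R)$. By (6.2), $d|\nabla\eta|\le2d/|x|\le CN^{-\alpha/\beta}$ almost everywhere.

Hence $J(R)\le C(\varepsilon+N^{-\alpha/\beta})^pJ(sR)$, with $C$ independent of $\varepsilon,N,\lambda,U$. Fix $\varepsilon$ and $N$ so that
$$J(sR)\ge2J(R)\quad\text{whenever }R\text{ is not good}.\tag{6.5}$$
Since $J$ is bounded and eventually positive, there are arbitrarily large good $R$. Letting $\lambda\uparrow\sup_Uh$ proves the first assertion.

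*Step 3: all large scales.* In case (I), take $\lambda=\frac12$, so that $w\ge V/2$. Let $R$ be good, with associated point $x$. By the interior $C^{1,\alpha}$ estimate, $P\ge\varepsilon/2$ on $B(x,cd(x))$. This ball lies in $U\cap E_{s^kR}$ for a fixed $k\ge1$, so $J(s^kR)\ge c$.

By (6.5) and the bound on $J$, one of $s^kR,\dots,s^{k'}R$ is good, where $k'$ is fixed. Thus there is a sequence of good scales tending to infinity with bounded successive ratios. Enlarging $C_*$ finishes the proof. ∎

**Proposition 6.3.** *If $V$ is a kernel and $u$ is $p$-harmonic with $V\le u\le\Lambda V$, then $u/V$ is constant.*

*Proof.* By Lemma 6.2 and the $C^{1,\alpha}$ estimate, for all large $R$ each component of $G$ contains a ball $B(x,c|x|)$ with $x\in\mathcal K_R$. Balls in different components are disjoint. By comparing volumes, $G$ has at most $N_0$ components, where $N_0$ depends only on the fixed constants.

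Given $R_j\to\infty$, dilate $\{\rho=R_j\}$ to the unit sphere and divide $u$ and $V$ by $v(R_j)$. By (E), a subsequence converges to a triple $(\Omega',V',u')$ that satisfies the hypotheses with the same constants. Call this triple a *zoom*.

*A zoom of a nonconstant quotient is nonconstant.* Suppose $u'=cV'$. Apply the stationary case of Lemma 3.1 in small balls covering the unit sphere. It shows that $h\to c$ uniformly on $\Omega\cap\{\rho=R_j\}$. Both $u$ and $V$ tend to zero as $\rho\to0$, so the comparison principle applies in $\Omega\cap\{\rho<R_j\}$. It gives $h\equiv c$.

Call a component of $G$ *flat* if $h$ is constant on it. Suppose $h$ is nonconstant, and let $U_1,\dots,U_k$ be the flat components, where possibly $k=0$. Any point with $\nabla h\ne0$ lies in $G$, so there is also a component $U_0$ that is not flat. Put $\lambda=\sup_{U_0}h$.

By Lemma 6.2, choose $R_j\to\infty$ and $x_j^0\in U_0\cap\mathcal K_{R_j}$ with $h(x_j^0)\to\lambda$. Choose also $x_j^i\in U_i\cap\mathcal K_{R_j}$ for $1\le i\le k$. Zoom along a subsequence for which the rescaled points converge. Their limits $x^0,\dots,x^k$ satisfy $P'\ge\varepsilon$, so they lie in components $U_0',\dots,U_k'$ of $G'$.

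By $C^1_{\rm loc}$ convergence, each compact path in $G'$ has a neighbourhood contained in the rescaled $G$ for all large $j$. This has three consequences:

- the components $U_0',\dots,U_k'$ are distinct;
- $U_1',\dots,U_k'$ are flat;
- $h'\le\lambda$ on $U_0'$, with equality at $x^0$.

In $U_0'$, the function $\lambda V'-u'\ge0$ solves a locally uniformly elliptic equation, by (D). By the strong maximum principle, $U_0'$ is flat too.

So the zoom has a nonconstant quotient and at least $k+1$ flat components. Repeating the construction $N_0+1$ times gives a contradiction. ∎

## 7. Ancient solutions

**Proposition 7.1.** *Let $p>n$, and let $V$ be a kernel with pole $\infty$. Assume that, for some $\gamma<p/(p-2)$,*
$$V(x)\ge K^{-1}(d(x)/R)^\gamma v(R)\quad\text{whenever }|x|<R.\tag{7.1}$$
*If $u$ is a solution in $\Omega\times(-\infty,0]$ with $V\le u\le\Lambda V$, then $u=\lambda V$ for a constant $\lambda$.*

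*Proof. Step 1: $u$ is nondecreasing in time.* We use the scaling argument of Bénilan and Crandall [BC]. It requires a comparison principle in the unbounded domain, which we now prove.

Fix $t_0<0$, $k>1$ and $\delta>0$. For $t_0\le t\le t_0+k^{2-p}|t_0|$, consider the solution
$$y(x,t)=\delta+k\,u\big(x,\ t_0+k^{p-2}(t-t_0)\big).$$
The function $w=(u-y)_+$ vanishes at time $t_0$ and near $\partial\Omega$. Also $z=w/y\le\Lambda$. Put
$$F=A(\nabla u)-A(\nabla y),\quad g=|\nabla u|+|\nabla y|,\quad X=g^{p-2}|\nabla w|^2,\quad Y=g^pz^2.$$
For $b\in(0,1)$ and a cutoff $\eta(x)$, the two equations give
$$\begin{aligned}\frac d{dt}\int w^2y^{-b}\eta^p={}&\int y^{-b}\eta^p\Big[-2F\cdot\nabla w+2bz\big(F\cdot\nabla y+A(\nabla y)\cdot\nabla w\big)-b(b+1)z^2|\nabla y|^p\Big]\\&+p\int y^{-b}\eta^{p-1}w\,\big(bzA(\nabla y)-2F\big)\cdot\nabla\eta.\end{aligned}$$

On $\{w>0\}$ we have $g\le2|\nabla y|+|\nabla w|$, so $Y\lesssim z^2|\nabla y|^p+X$. The square bracket is therefore at most
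$$-cX+Cb\sqrt{XY}-b(cY-CX).$$
For a small fixed $b$, this is at most $-c'(X+Y)$.

The second integrand, without the factor $y^{-b}$, is at most
$$C(X+Y)^{1/2}g^{(p-2)/2}zy\,\eta^{p-1}|\nabla\eta|\le c'(X+Y)\eta^p+Cz^2y^p|\nabla\eta|^p,$$
by two applications of Young's inequality. Thus
$$\frac d{dt}\int w^2y^{-b}\eta^p\le C\int w^2y^{-b}\,y^{p-2}|\nabla\eta|^p.$$

By (7.1), $v(R)\lesssim R^\gamma$ for $R\ge1$. So $y^{p-2}R^{-p}\lesssim R^{-\theta}$ on $B_{2R}$. Hence $I(R)=\sup_t\int_{\Omega\cap B_R}w^2y^{-b}$ satisfies
$$I(R)\le CR^{-\theta}I(2R)\qquad(R\ge1),$$
with $C$ independent of $R$. Since $I$ grows at most polynomially, finitely many iterations show that $I(R)\to0$ as $R\to\infty$. As $I$ is nondecreasing, $w=0$.

Let $\delta\to0$. Given $t_0<t<t'\le0$, choose $k^{p-2}=(t'-t_0)/(t-t_0)$. We obtain $u(x,t)\le ku(x,t')$. Letting $t_0\to-\infty$ gives $u(x,t)\le u(x,t')$.

*Step 2: the limit in the past.* As $t\to-\infty$, $u(\cdot,t)$ decreases to a limit. By interior estimates applied to time translates, this limit is $p$-harmonic. By Proposition 6.3, it is a multiple of $V$.

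*Step 3: conclusion.* By Step 1 and the continuity of $\nabla u$, the function $u(\cdot,0)$ is $p$-subharmonic. Let $\lambda=\sup u(\cdot,0)/V$, so that $u\le\lambda V$ at all times.

Take $R_j$ and $x_j$ from Lemma 6.2(II). Zoom along $R_j$, rescaling time by $\tau_j=R_j^pv(R_j)^{2-p}$, which tends to infinity. The limit $(\Omega',V',u')$ satisfies the hypotheses of the proposition. Moreover $u'\le\lambda V'$, with equality at a point $(x,0)$ where $\nabla V'(x)\neq0$.

By (D) and the parabolic strong maximum principle, $u'=\lambda V'$ on $B\times(-\infty,0]$ for a small ball $B$ about $x$. Apply Step 2 to $u'$. Its limit in the past must be $\lambda V'$ on all of $\Omega'$. Monotonicity then forces $u'\equiv\lambda V'$.

Finally, Lemma 3.1 applied to the rescaled solutions shows that the supremum of $|u/V-\lambda|$ over $(\Omega\cap B_{R_j/2})\times(-\tau_j/2,0]$ tends to zero. These cylinders exhaust $\Omega\times(-\infty,0]$, so $u=\lambda V$. ∎

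## 8. Proof of Theorem 3

**(i)** By (3.4), the oscillation is bounded. Suppose it does not tend to zero uniformly. Then there are domains, pairs of functions and scales $s_j\to0$ for which it stays above a positive constant.

Rescale $B(\xi_j,s_jr_j)$ to $B_1$ and normalize both functions at the corkscrew point. By (2.1), (3.4) and (E), a subsequence converges to two comparable kernels with pole $\infty$. By Proposition 6.3 they are proportional. The stationary case of Lemma 3.1, applied in $B_2$, shows that the rescaled quotients converge to a positive constant uniformly in $B_1$. This is a contradiction.

**(ii)** Let $\xi=0$, let $u,V$ be the two functions, and put $\rho=1/|x|$. We first check (6.2) for large $R$. Its first two bounds and its last bound follow from Harnack chains and from (2.1) in boundary balls that avoid $0$.

For the remaining bound, extend $V$ by zero. By the maximum principle, $v(1/r)-V$ is a nonnegative supersolution in $\{|x|>r\}$. By the exterior corkscrew condition, it equals $v(1/r)$ on a ball of radius $r$ in $\{2r<|x|<4Mr\}$. The weak Harnack inequality gives $V\le(1-c)v(1/r)$ on $|x|=4Mr$. Iteration proves the bound, after decreasing $\alpha$.

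By (3.4) and Harnack chains, $u/V$ is comparable to a constant on each small sphere $\Omega\cap\partial B_r$, uniformly in $r$. The comparison principle extends this to $\Omega\setminus B_r$. After multiplying $u$ by a constant, we therefore have $V\le u\le\Lambda V$ in $\Omega$.

Zoom at $0$. The limit satisfies the hypotheses of Proposition 6.3, so its quotient is a constant $c$. By Lemma 3.1, $u/V\to c$ uniformly on a sequence of spheres shrinking to $0$. Comparison outside these spheres gives $u=cV$.

**(iii)** By (5.1) and interior estimates, it suffices to show that $\operatorname{osc}_{\mathcal Q(\zeta,t_*,s)}f\to0$ as $s\to0$, uniformly over all admissible solutions and all such cylinders.

Suppose this fails along a sequence with $s_j\to0$. Rescale the cylinders to $Q_1$ as in Section 5. By (5.1), the regions where Theorem 1(b) holds expand to all of space and all negative times. By (E), we obtain in the limit a kernel $V'$ with pole $\infty$ and an ancient solution $u'$ comparable to it. Condition (1.1) gives (7.1) for $V'$.

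By Proposition 7.1, $u'=\lambda V'$. Lemma 3.1, applied on a larger fixed cylinder, shows that the rescaled quotients converge to $\lambda$ uniformly on $Q_1$. This contradiction completes the proof. ∎
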